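\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hy}{\hat y}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lc}{lc}

\title{Bethe equations, formal arcs\\ and positivity for cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

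\begin{document}
\maketitle

\begin{abstract}
We prove that a composition of cluster transformations has a Laurent expansion with nonnegative coefficients, for an arbitrary integer exchange matrix with zero diagonal. The only assumption is a sign condition at the index being mutated. This contains the positivity conjecture of Fomin and Zelevinsky in its original generality, where there is no symmetrizer. The coefficients are identified with multiplicities of spaces of formal arcs.
\end{abstract}

\tableofcontents

\section*{Introduction}

Nagao (\cite{N}) obtained a transformation formula for Donaldson-Thomas generating series under a sequence of mutations. He deduced that the Laurent coefficients of cluster variables are Euler characteristics of quiver Grassmannians. Such a description does not determine the signs of the coefficients. It also needs a $3$-Calabi-Yau category, and hence a skew-symmetric exchange matrix.

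Fomin and Zelevinsky asked only that the \emph{signs} of the exchange matrices be skew-symmetric, and they conjectured positivity in that generality (\cite[\S 3]{FZ}). In general there is then no compatible Poisson structure. We work in a still wider setting, by the following method:
\begin{quote}
Count solutions of Bethe equations over a valued field, and prove a transformation formula for the generating series. Regard these series as functions on a mirror space, and recover the cluster variables from the formal arcs on which all of them are regular.
\end{quote}
The main results are
\begin{itemize}
\item[(1)] Theorem \ref{A}: the transformation formula, for an arbitrary integer matrix, and
\item[(2)] Theorems \ref{B} and \ref{C}: positivity for cluster variables and for upper cluster algebras.
\end{itemize}

\subsection*{Transformation formula of the counting series}

Let $I=\{1,\dots,n\}$ and let $B=(b_{ij})_{i,j\in I}$ be any integer matrix with zero diagonal. An index $k$ is \emph{admissible} if
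\[
b_{ki}\neq0\ \Longrightarrow\ b_{ki}b_{ik}<0\qquad(i\in I).
\]
A sequence of mutations is admissible if each step is made at an index which is admissible at that moment. Nothing is assumed about the other entries or about other sequences.

For $h\in\Z^I$ and polynomials $\tau_i(z)$, consider the \emph{Bethe equations} for monic polynomials $Q_i(z)$ of degree $d_i$:
\[
\tau_i\,z^{h_i}\prod_jQ_j^{\,b_{ji}}=-1\quad\text{at every root of }Q_i.
\]
Take $\tau_i$ generic of valuation $\theta_i$, and let $n_d^h(\theta)$ be the number of nondegenerate solutions with all roots in the open unit disc. We put
\begin{equation}\label{theta}
\vt_h^\theta=A^h\sum_{d\in\N^I}n^h_d(\theta)\,Y^d,\qquad Y_j=t_j\prod_iA_i^{b_{ji}},
\end{equation}
where $A_i$ and $t_i$ are variables.

\begin{thm}[$=$ Corollary \ref{equiv} and Theorem \ref{mut}]\label{A}
\begin{itemize}
\item[\textup{(1)}] For generic $\theta\in\R^I$, the family $(\vt^\theta_h)_{h}$ is independent of $\theta$ up to one formal change of the variables $A_i$.
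\item[\textup{(2)}] If $k$ is admissible and $\theta_k<0$, then the series $\vt'$ of the mutated matrix satisfy
$\vt_h^\theta=t_k^{\max(h_k,0)}\,\vt'^{\,\theta'}_{h'}$
under explicit changes of $h$, $\theta$ and the variables.
\end{itemize}
\end{thm}

\subsection*{Positivity of compositions of cluster transformations}

We allow coefficients in any torsion-free Abelian group $\PP$, without normalization (\S\ref{seeds}). The monomials $\hy_j$ are the ratios of the two terms in the exchange relations.

\begin{thm}\label{B}
Suppose that a seed with cluster $x$ is joined to another seed by an admissible sequence. Then every cluster monomial of the latter is of the form
\[
p\cdot x^\gamma\sum_{v\in\Z^I}m_v\,\hy^{\,v},\qquad p\in\PP,\quad\gamma\in\Z^I,\quad m_v\in\N,
\]
where the sum is finite. The number $m_v$ is the rank of the ring of regular loops of degree $v$ defined in \S\ref{loops}.
\end{thm}

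In a cluster algebra in the sense of \cite{FZ}, every matrix in the mutation class is sign-skew-symmetric. This is the \emph{totally sign-skew-symmetric} case. All sequences are then admissible, so Theorem \ref{B} contains the positivity conjecture.

The conjecture was proved by Lee and Schiffler for skew-symmetric matrices (\cite{LS}), by Gross, Hacking, Keel and Kontsevich for skew-symmetrizable ones (\cite{GHKK}), and by Huang and Li for acyclic sign-skew-symmetric ones (\cite{HL}). The preprint \cite{LP} of Li and Pan gives an argument for the totally sign-skew-symmetric case, by a recursion on Newton polytopes. We have not checked that argument and do not use it.

Theorem \ref{B} removes the hypothesis on the mutation class altogether. For example, take
\[
B=\begin{pmatrix}0&-1&2&1\\2&0&-1&-2\\-1&1&0&0\\-1&1&0&0\end{pmatrix}.
\]
The sequence $(1,3,4,1)$ starting from $\mu_1B$ is admissible, although it passes through $\mu_3B$, whose $(1,2)$ and $(2,1)$ entries both equal $1$.

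\subsection*{Application to upper cluster algebras}

For a seed with principal coefficients, let $\cU$ be the ring of elements which are Laurent in its cluster and in the $n$ adjacent clusters.

\begin{thm}\label{C}
The ring $\cU$ is spanned over $\Z$ by elements which are Laurent polynomials with nonnegative coefficients in every seed reached by an admissible sequence.
\end{thm}

In the totally sign-skew-symmetric case $\cU$ is the upper cluster algebra, and a positive basis of it is asserted in \cite{LP}.

\subsection*{Contents}

After the preliminaries in \S\ref{prelim}, we study the Bethe equations in \S\ref{bethe} and prove Theorem \ref{A} in \S\ref{trans}. Regular loops are introduced in \S\ref{loops}. The two theorems on their multiplicities are stated in \S\ref{stat} and proved in \S\ref{proof}. Theorems \ref{B} and \ref{C} are deduced in \S\ref{appl}. The proofs use only standard valuation theory and commutative algebra. In particular the Laurent phenomenon is not assumed.

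\subsection*{Comments}

\noindent(1) The use of rational curves to produce theta functions and walls comes from \cite{GPS,GHKK,AG}, and especially from the non-archimedean counts of Keel and Yu (\cite{KY}). Keel and Yu assume that the variety is affine, so we give direct proofs. The exchange of $Q_k$ with a complementary factor in \S\ref{mutsec} is the duality of Benini, Park and Zhao (\cite{BPZ}); compare also \cite{MV}. The factorization in \S\ref{factid} is modelled on that of zastava spaces (\cite{FM}).

\smallskip
\noindent(2) Without a symmetrizer, the normal vector of a wall can have entries of both signs, and walls can enter the positive orthant. The identification of theta functions with cluster monomials in \cite{GHKK} is then unavailable. The second step of our method, the passage to arcs, is designed to be insensitive to such walls.

\smallskip
\noindent(3) We prove nothing about quantum cluster algebras. Their positivity is known for skew-symmetric matrices (\cite{D}), and our method does not settle the skew-symmetrizable case.

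\section{Preliminary}\label{prelim}

We write $[a]_+=\max(a,0)$ and $\N=\Z_{\ge0}$. The standard basis of $\Z^I$ is $(\epsilon_i)$, and $\langle\ ,\ \rangle$ is the standard pairing. We put $|d|=\sum d_i$ and denote the transpose of $B$ by $B^*$.

\subsection{Seeds and mutations}\label{seeds}

A \emph{seed} consists of an integer matrix $B$ with zero diagonal, elements $p_j^\pm\in\PP$, and elements $x_1,\dots,x_n$ algebraically independent over $\Z\PP$. We put
\[
\hy_j=\frac{p_j^+}{p_j^-}\prod_ix_i^{b_{ij}}.
\]
A \emph{mutation} at an admissible index $k$ is a seed with $x_i'=x_i$ for $i\ne k$, with $p_k'^\pm=p_k^\mp$, with row and column $k$ of $B$ negated, and with
\begin{gather*}
x_kx_k'=p_k^+\prod_ix_i^{[b_{ik}]_+}+p_k^-\prod_ix_i^{[-b_{ik}]_+},\\
b'_{ij}=b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+,\qquad
\frac{p_j'^+}{p_j'^-}=\frac{p_j^+\,(p_k^+)^{[b_{kj}]_+}}{p_j^-\,(p_k^-)^{[-b_{kj}]_+}}
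\end{gather*}
for $i,j\neq k$. The exchange patterns of \cite{FZ} are of this form. Admissibility implies that $B'$ has zero diagonal and that $k$ is admissible for $B'$. The old seed is then a mutation of the new one, so admissible sequences can be reversed. Direct substitution gives, for $j\ne k$,
\begin{equation}\label{ymut}
\begin{gathered}
x_k'=p_k^+x_k^{-1}(1+\hy_k^{-1})\prod_ix_i^{[b_{ik}]_+},\\
\hy_k'=\hy_k^{-1},\qquad
\hy_j'=\hy_j\,\hy_k^{[-b_{kj}]_+}(1+\hy_k^{-1})^{-b_{kj}}.
\end{gathered}
\end{equation}

The coefficients are \emph{principal} if the ratios $p_j^+/p_j^-$ form a basis of $\PP$. In this case we define $\cU$ using the exchange relations for all $k$, admissible or not. Thus a Laurent polynomial lies in $\cU$ if and only if, for all $k$ and all $a>0$, its coefficient of $x_k^{-a}$ is divisible by $(1+\hy_k)^a$.

\subsection{Leading terms}

Let $K=\C((T^\R))$ be the field of Hahn series. It is algebraically closed and has no proper immediate extension. Let $\val$ be its valuation, $\oo$ its valuation ring, and $\lc(a)\in\C^*$ the leading coefficient of $a\ne0$. Let $G$ be the group of field automorphisms of $K$ which preserve the leading term of every element.

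\begin{lem}\label{orbit}
Let $\cC\subset K^r$ be $G$-stable, and let $\pi=(\pi_1,\dots,\pi_r)$ be rational functions over $\Q$ which are defined on $\cC$. Suppose that $\pi_j$ has the same leading term $c_jT^{\gamma_j}$ at all points of $\cC$, and that $c_1,\dots,c_r$ are algebraically independent over $\Q$. Then for every $b\in K^r$ with these leading terms, $\cC\cap\pi^{-1}(b)$ is a finite set of representatives of $\cC/G$.

In particular, for several such sets whose numbers $c_j$ are jointly independent, we have $\#((\prod_s\cC_s)/G)=\prod_s\#(\cC_s/G)$.
\end{lem}

\begin{proof}
First, $G$ is transitive on the possible $b$. Choose commuting derivations $\partial_j$ of $\C$ with $\partial_jc_i=\delta_{ij}$. For $\varepsilon_j\in K$ of positive valuation, the Taylor formula
\[
\sum_\gamma a_\gamma T^\gamma\longmapsto\sum_{\gamma}\sum_{\alpha\in\N^r}\frac{\partial^\alpha a_\gamma}{\alpha!}\,\varepsilon^\alpha T^\gamma
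\]
defines an embedding $K\to K$ which preserves leading terms. It is onto, because $K$ is an immediate extension of its image. It sends $c_jT^{\gamma_j}$ to $(c_j+\varepsilon_j)T^{\gamma_j}$.

The $b_j$ are algebraically independent, so $\pi^{-1}(b)$ is finite and algebraic over $\Q(b)$. Let $\sigma\in G$ fix $b$, and let $a$ be algebraic over $\Q(b)$. Choose $l\geq1$ with $\sigma^la=a$ and put $\delta=\sigma a-a$. Then $\sum_{j=0}^{l-1}\sigma^j\delta=0$. If $\delta\ne0$, this sum has leading coefficient $l\cdot\lc(\delta)\ne0$. Hence $\sigma$ fixes $\pi^{-1}(b)$ pointwise. For the last statement, apply the first to the product.
\end{proof}

\section{Bethe equations}\label{bethe}

\subsection{The counting series}

A \emph{configuration} of degree $d\in\N^I$ is a tuple $Q$ of monic polynomials $Q_i\in K[z]$ of degree $d_i$ such that $z\prod_iQ_i$ is squarefree. For $h\in\Z^I$ we put
\[
\psi_i=z^{h_i}\prod_jQ_j^{\,b_{ji}}.
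\]
Let $\beta_i(Q)$ be the polynomial of degree $<d_i$ which is congruent to $-1/\psi_i$ modulo $Q_i$.

Fix $M>\max d_i$ and $\theta\in\R^I$. A tuple $\tau$ of polynomials of degree $<M$ has \emph{type $\theta$} if $T^{-\theta_i}\tau_i\in\oo[z]$ and the $nM$ coefficients of the reductions $\bar\tau_i\in\C[z]$ are algebraically independent. A \emph{solution} is a configuration such that
\begin{equation}\label{eqn}
\tau_i=\beta_i(Q)+Q_i\rho_i\qquad(i\in I)
\end{equation}
for some polynomials $\rho_i$. The map $(Q,\rho)\mapsto\tau$ is a rational map between affine spaces of dimension $nM$. Hence there are finitely many solutions, and for each of them the coordinates of $(Q,\rho)$ are algebraically independent.

\begin{defn}
A root is \emph{small} if it has positive valuation. We denote by $n^h_d(\theta)$ the number of solutions with only small roots, and define $\vt^\theta_h$ by \eqref{theta}.
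\end{defn}

We have $n_0^h=1$ and $Y^d=t^dA^{B^*d}$. Independence of $\tau$ and $M$ is shown in \eqref{local}.

\begin{lem}\label{fan}
The function $n^h_d$ is constant on the relatively open cones of a finite complete rational fan. Let $\tau$ have type $\theta$ and let $\eta\in\R^I$. Choose a valuation $\val'$ of $\C$ which extends the monomial valuation of $\Q(\bar\tau)$ giving weight $\eta_i$ to all coefficients of $\bar\tau_i$. Then for small $s>0$, the number $n_d^h(\theta+s\eta)$ counts the solutions for $\tau$ whose roots $\zeta$ all satisfy
\[
\val\zeta>0,\qquad\text{or}\qquad\val\zeta=0\ \text{ and }\ \val'(\lc\zeta)>0.
\]
\end{lem}

\begin{proof}
Let $q_j$ be the non-leading coefficients of $Q$. Form the product of $\lambda_0+\sum\lambda_jq_j$ over all solutions and clear denominators. This gives a polynomial $C$ over $\Q$ in $\lambda$ and the coefficients of $\tau$.

Take a valuation of any rank which is monomial on $\Q[\tau]$. The normalized reduction of a linear factor is a multiple of $\lambda_0$ exactly when all roots of the solution have positive valuation. By Gauss' lemma, the number of such solutions is the least $\lambda_0$-degree of a monomial of $C$ of minimal weight. Apply this to $\val$ and to the lexicographic valuation $(\val,\val'\circ\lc)$.
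\end{proof}

\subsection{Factorization}

Let $\xi\in\C$ and $\phi_i\in\C[z]/(z-\xi)^{d_i}$. We represent $\phi_i$ by a polynomial of degree $<d_i$. Let $\cC_\xi(d,\phi)$ be the set of configurations such that $Q_i$ and $T^{-\theta_i}\beta_i(Q)$ lie in $\oo[z]$ and reduce to $(z-\xi)^{d_i}$ and $\phi_i$ respectively. If $\xi\neq0$, we form $\beta_i$ with $0$ in place of $h$. This set is $G$-stable.

Fix $\tau$ of type $\theta$, distinct numbers $\xi_0=0,\xi_1,\dots,\xi_r$, and a decomposition $d=d^0+\dots+d^r$ with $d^s\ne0$ for $s>0$. Put $\lambda^0=h+B^*d^0$, and $\lambda^s=B^*d^s$ for $s>0$. Let $\phi^s_i$ be the class of
\[
\bar\tau_i(z)\prod_{s'\ne s}(z-\xi_{s'})^{\lambda_i^{s'}}\quad\text{modulo }(z-\xi_s)^{d^s_i}.
\]
Let $L_s\subset\C$ be the field generated by $\xi_s$ and the coefficients of $\phi^s$.

\begin{prop}\label{fact}
Assume that $\operatorname{trdeg}L_s\le|d^s|$ for $s>0$. Then $\operatorname{trdeg}L_s=|d^s|$ for all $s$, and the number of solutions in which $Q_i$ reduces to $\prod_s(z-\xi_s)^{d_i^s}$ is
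\[
\prod_{s=0}^r\#\bigl(\cC_{\xi_s}(d^s,\phi^s)/G\bigr).
\]
\end{prop}

\begin{proof}
Let $\mathcal Y$ be the set of pairs $(Q,\rho)$ such that $Q$ has the given reduction and the right side of \eqref{eqn} has the same leading terms as $\tau$. By Lemma \ref{orbit}, the required number is $\#(\mathcal Y/G)$.

Factor $Q_i=\prod_sQ_i^s$ according to the residues of the roots. We have $\oo[z]/Q_i=\prod_s\oo[z]/Q_i^s$. In the $s$-th factor, $Q_j^{s'}$ is a unit for $s'\ne s$, and so is $z$ if $s\ne0$. Hence we have a $G$-equivariant bijection
\[
\mathcal Y\simeq\mathcal P\times\prod_s\cC_{\xi_s}(d^s,\phi^s).
\]
Here $\mathcal P$ consists of the $\rho$ such that $T^{-\theta_i}\rho_i$ reduces to the quotient $\bar\rho_i$ of $\bar\tau_i$ by $\prod_s(z-\xi_s)^{d_i^s}$.

The fields $L_s$ and the $nM-|d|$ coefficients of $\bar\rho$ generate a field containing all coefficients of $\bar\tau$. Also $\operatorname{trdeg}L_0\le|d^0|$. So all the inequalities are equalities, and the $L_s$ and the coefficients of $\bar\rho$ are jointly algebraically independent.

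Choose a transcendence basis of $L_s$ among $\xi_s$ and the coefficients of $\phi^s$. Its members are leading coefficients of rational functions of $Q^s$, namely the mean of the roots and the coefficients of $\beta(Q^s)$. The last statement of Lemma \ref{orbit} now applies, and $\mathcal P$ is one orbit.
\end{proof}

The group $\operatorname{Aut}\C$ acts on $K$ coefficientwise and normalizes $G$. The case $r=0$ therefore gives
\begin{equation}\label{local}
n_d^h(\theta)=\#\bigl(\cC_0(d,\phi)/G\bigr)
\end{equation}
for every $\phi$ with algebraically independent coefficients.

\subsection{Roots away from the origin}

For $d\ne0$, consider the points $c\in(\C^*)^I$ with the following property. There are distinct $\zeta_a\in K$ with colours $i(a)\in I$, where $d_i$ of them have colour $i$, such that
\begin{equation}\label{lead}
c_{i(a)}\prod_{a'\neq a}\lc(\zeta_a-\zeta_{a'})^{b_{i(a')i(a)}}=-1\quad\text{for all }a.
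\end{equation}
Let $H_d$ be the Zariski closure of this set. It is stable under $\operatorname{Aut}\C$, hence defined over $\Q$. It imposes no condition on $c_i$ if $d_i=0$. Rescaling the $\zeta_a$ shows that it is stable under multiplication by $\xi^{B^*d}$ for $\xi\in\C^*$, where we write $\xi^\lambda=(\xi^{\lambda_i})_i$.

\begin{lem}\label{proper}
$H_d\neq(\C^*)^I$.
\end{lem}

\begin{proof}
We use induction on $|d|$. The case $|d|=1$ is clear. Otherwise let $\delta$ be the least valuation of a difference $\zeta_a-\zeta_{a'}$. Group together the points whose differences have valuation $>\delta$. There are at least two groups, of degrees $d^s$. Put $\lambda^s=B^*d^s$. Then there are distinct $\xi_s\in\C$ with
\[
c^s:=c\prod_{s'\ne s}(\xi_s-\xi_{s'})^{\lambda^{s'}}\in H_{d^s}\quad\text{for all }s.
\]
Fix the $d^s$, and let $W$ be an irreducible component of the variety of such $(c,\xi)$. It suffices to show that $c\colon W\to(\C^*)^I$ is not dominant. Suppose that it is, and take a general point of $W$. To a tangent vector we attach the $\C^I$-valued rational function
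\[
V(z)=\frac{\dot c}{c}-\sum_s\frac{\dot\xi_s\lambda^s}{z-\xi_s}.
\]
If $\dot\xi_s=0$, then $V(\xi_s)=\dot c^s/c^s$. The map $(w,\kappa)\mapsto c^s(w)\kappa^{\lambda^s}$ takes values in $H_{d^s}$. By induction, $\lambda^s$ and all the vectors $\dot c^s/c^s$ therefore lie in one hyperplane.

We claim that $\det(V_1,\dots,V_n)$ is constant in $z$ for any $n$ tangent vectors. Fix $s$. After a linear change we may assume $\dot\xi_s=0$ for $V_2,\dots,V_n$. The determinant then has at most a simple pole at $\xi_s$. Its residue is a multiple of $\det(\lambda^s,V_2(\xi_s),\dots,V_n(\xi_s))=0$. The determinant is also regular at $\infty$, which proves the claim.

By dominance we can choose $V_1,\dots,V_n$ with nonzero determinant. The variety $W$ is stable under simultaneous translation of the $\xi_s$. This gives a tangent vector with $V_0=-\sum\lambda^s/(z-\xi_s)$. Since $V_0(\infty)=0$, every determinant involving $V_0$ vanishes identically. Cramer's rule gives $V_0=0$. So all $\lambda^s$ vanish and $c=c^s\in H_{d^s}$ on $W$, a contradiction.
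\end{proof}

Let $m\in\Z^I$ be primitive. We call $(d,\kappa)$ a \emph{wall pair} for $m$ if the hypersurface $\{c\mid c^m=\kappa\}$ lies in $H_d$, where $\kappa\in\C^*$. The hypersurface is then a component of $H_d$. Consequently $\kappa$ is algebraic, $m_i=0$ whenever $d_i=0$, and
\begin{equation}\label{tangent}
\langle m,B^*d\rangle=0.
\end{equation}
For a given $d$, only finitely many $(m,\kappa)$ occur.

We write $\theta^\perp=\{m\in\Z^I\mid\langle m,\theta\rangle=0\}$.

\begin{cor}\label{pair}
Let $\theta^\perp=\Z m\neq0$, $\xi\ne0$ and $d\ne0$. Assume that $\cC_\xi(d,\phi)\neq\emptyset$ and that $\phi_i(\xi)\ne0$ whenever $d_i>0$. Then $m_i=0$ whenever $d_i=0$, and $(d,\phi(\xi)^m)$ is a wall pair.
\end{cor}

\begin{proof}
The roots of a member of $\cC_\xi(d,\phi)$ satisfy \eqref{lead} with $c_i=\phi_i(\xi)$. For $\chi\in\operatorname{Hom}(\R,\C^*)$, apply the automorphism $T^\gamma\mapsto\chi(\gamma)T^\gamma$ of $K$. It shows that $(\chi(\theta_i)c_i)_i\in H_d$. These points fill the coset of $\{c^m=1\}$ through $c$.
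\end{proof}

\section{Transformation of the counting series}\label{trans}

\subsection{Wall-crossing}

Suppose that $\theta^\perp=\Z m\ne0$. For a wall pair $(d,\kappa)$, let $(\xi,\phi)$ be a generic point over $\overline\Q$ of the irreducible hypersurface $\phi(\xi)^m=\kappa$. The number $N_{d,\kappa}=\#(\cC_\xi(d,\phi)/G)$ is finite by Lemma \ref{orbit}. It is independent of the generic point, by the action of $\operatorname{Aut}\C$. We put
\[
f=\prod_\kappa\Bigl(1+\sum_dN_{d,\kappa}Y^d\Bigr).
\]

\begin{thm}\label{wc}
If $\pm\langle m,\eta\rangle>0$, then the coefficientwise limit of $\vt_h^{\theta+s\eta}$ as $s\to+0$ is
\[
\vt_h^{\theta,\pm}:=A^h\sum_dn^h_d(\theta)\,Y^df^{[\mp\langle m,h+B^*d\rangle]_+}.
\]
\end{thm}

\begin{proof}
We treat the sign $+$; the other follows on replacing $m$ by $-m$. Sort the solutions in Lemma \ref{fan} by their reductions $(\xi_s,d^s)$. For $s>0$ we have $\val'\xi_s>0$. Hence $\val'\bar\tau_i(\xi_s)=\eta_i$, and in particular $\bar\tau_i(\xi_s)\ne0$. By Corollary \ref{pair}, $(d^s,\kappa_s)$ is a wall pair for $\kappa_s=\phi^s(\xi_s)^m$. By \eqref{tangent}, this last equation reads
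\begin{equation}\label{position}
\bar\tau(\xi_s)^m\,\xi_s^{\,a}=\kappa_s,\qquad a=\langle m,h+B^*d^0\rangle.
\end{equation}

Conversely, take wall pairs $(d^s,\kappa_s)$ and distinct nonzero $\xi_s$ which satisfy \eqref{position} and $\val'\xi_s>0$. Proposition \ref{fact} applies and shows that $(\xi_s,\phi^s)$ is generic on its hypersurface. So the number of solutions with this reduction is $n^h_{d^0}(\theta)\prod_{s>0}N_{d^s,\kappa_s}$.

For fixed $\kappa$, equation \eqref{position} forces $a\cdot\val'\xi=-\langle m,\eta\rangle$. It therefore has no root with $\val'\xi>0$ if $a\ge0$. If $a<0$, the Newton polygon gives exactly $-a$ such roots. They are simple, since the corresponding edge polynomial is a binomial. Different $\kappa$ give disjoint sets of roots. Each root is either unused or carries one wall pair $(d,\kappa)$. Summing over these choices gives the factor $f^{[-a]_+}$.
\end{proof}

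A \emph{substitution} is a map $A_i\mapsto A_iU_i(Y)$, $t_i\mapsto t_i$, with $U_i\in\Q[[Y]]$ and $U_i(0)=1$. Substitutions form a group. Two families $(\vt_h)_{h\in\Z^I}$ are \emph{equivalent} if one substitution takes the first to the second. By \eqref{tangent}, the substitution $A_i\mapsto A_if^{m_i}$ fixes $f$. It takes $\vt^{\theta,+}$ to $\vt^{\theta,-}$.

\begin{cor}\label{equiv}
The families $\vt^\theta$ with $\theta^\perp=0$, and the families $\vt^{\theta,\pm}$ with $\theta^\perp$ of rank one, are all equivalent.
\end{cor}

\begin{proof}
Join two given points to a point $\theta^*$ whose coordinates are algebraically independent over theirs. Let $\theta$ be one of the two points. Suppose that $m,m'\in\Z^I\setminus0$ vanish at a point of the segment $(\theta,\theta^*]$. Neither vanishes at $\theta^*$, so neither vanishes at $\theta$. We have
\[
\langle m,\theta\rangle\langle m',\theta^*\rangle=\langle m',\theta\rangle\langle m,\theta^*\rangle,
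\]
so $m$ and $m'$ are proportional. Thus Theorem \ref{wc} applies wherever the segment meets a rational hyperplane. By Lemma \ref{fan}, the coefficients jump nowhere else.

Modulo any power of $(Y_1,\dots,Y_n)$, only finitely many $m$ have $f\neq1$. So the ordered product of the substitutions along the segment converges, and it gives the equivalence.
\end{proof}

\subsection{Mutation}\label{mutsec}

Let $k$ be admissible. For $i\neq k$ we put
\begin{align*}
h_k'&=-h_k,& h_i'&=h_i+[h_k]_+[b_{ki}]_+-[-h_k]_+[-b_{ki}]_+,\\
\theta_k'&=-\theta_k,&\theta_i'&=\theta_i+[-b_{ki}]_+\theta_k.
\end{align*}
The map $h\mapsto h'$ is a bijection. We identify the variables for $B$ and $B'$ by
\begin{equation}\label{mono}
A_k'=A_k^{-1}\prod_iA_i^{[-b_{ki}]_+},\quad A_i'=A_i,\quad t_k'=t_k^{-1},\quad t_i'=t_it_k^{[b_{ik}]_+}.
\end{equation}
Then $Y_k'=Y_k^{-1}$, $Y_i'=Y_iY_k^{[b_{ik}]_+}$ and $A'^{h'}=A^h(Y_k/t_k)^{[h_k]_+}$. We also write
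\[
\psi_k=\Pi^+/\Pi^-,\qquad\Pi^\pm=z^{[\pm h_k]_+}\prod_jQ_j^{[\pm b_{jk}]_+}.
\]

\begin{thm}\label{mut}
If $\theta_k<0$, then $\vt_h^\theta=t_k^{[h_k]_+}\,\vt'^{\,\theta'}_{h'}$.
\end{thm}

\begin{proof}
Put $d_k'=\deg\Pi^+-d_k$ and $d_i'=d_i$ for $i\ne k$. Then $Y'^{d'}=Y^dY_k^{-[h_k]_+}$. So we have to show that $n^h_d(\theta)=n'^{\,h'}_{d'}(\theta')$, where a count with a negative degree is $0$. Take $M$ large.

The $k$-th equation says that $Q_k$ divides $\Pi^-+\tau_k\Pi^+$. This polynomial has exactly $\deg\Pi^+$ small roots. So does the polynomial $\Pi^++\tau_k'\Pi^-$ which plays the same role for $B'$. We may therefore assume $d_k,d_k'\ge0$.

Given a solution with small roots, let $Q_k'$ be the monic polynomial formed from the remaining small roots. Then $zQ_k'\prod_iQ_i$ is squarefree. Indeed,
\[
(\Pi^-+\tau_k\Pi^+)/Q_k=R+\rho_k(0)\Pi^+,
\]
where $R$ is coprime to $\Pi^+$ and $\rho_k(0)$ is transcendental over the coefficients of $R$ and $Q$. Such a polynomial has simple roots, none of which is algebraic over those coefficients.

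Let $\cD$ be the set of tuples $(Q,Q_k')$ of the given degrees such that
\begin{itemize}
\item all roots are small and $zQ_k'\prod_iQ_i$ is squarefree, and
\item the remainder of $-T^{-\theta_i}/\psi_i$ is integral, and reduces to the remainder of $\bar\tau_i$. The modulus is $Q_i$ for $i\ne k$, and $Q_kQ_k'$ for $i=k$.
\end{itemize}
The proof of \eqref{local}, with the modulus $Q_kQ_k'$ in place of $Q_k$, gives $n_d^h(\theta)=\#(\cD/G)$. Define $\cD'$ in the same way from $B'$, $h'$, $\theta'$ and the power series
\[
\bar\tau_k'=1/\bar\tau_k,\qquad\bar\tau_i'=\bar\tau_i\,\bar\tau_k^{[-b_{ki}]_+},
\]
with the roles of $Q_k$ and $Q_k'$ exchanged. The first $M$ coefficients of these series are algebraically independent. Hence $n'^{\,h'}_{d'}(\theta')=\#(\cD'/G)$.

We claim that $\cD=\cD'$. The two conditions at $k$ are equivalent, because $\psi'_k=1/\psi_k$. Assume them. Then we can choose $\tilde\tau_k$ with the same leading terms as $\tau_k$, and a polynomial $U$, such that
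\[
\Pi^-+\tilde\tau_k\Pi^+=Q_kQ_k'U.
\]
Since $\theta_k<0$, the polynomial $T^{-\theta_k}U$ is integral and reduces to $\bar\tau_k$.

Now we use admissibility. If $b_{ki}>0$ then $Q_i\mid\Pi^-$, and if $b_{ki}<0$ then $Q_i\mid\Pi^+$. Eliminating $Q_k$ from $\psi_i$, we get modulo $Q_i$
\[
\psi_i\equiv\begin{cases}\psi_i'\cdot(\tilde\tau_k/U)^{b_{ki}}&b_{ki}\ge0,\\
\psi_i'\cdot U^{-b_{ki}}&b_{ki}\le0.\end{cases}
\]
So the two conditions at $i$ are equivalent as well.
\end{proof}

\subsection{Coordinate walls}

Let $\mathfrak J$ be the ideal of $\Q[Y_k][[Y_i:i\neq k]]$ generated by the $Y_i$ with $i\ne k$. Here $k$ need not be admissible.

\begin{lem}\label{shape}
If $\theta^\perp=\Z\epsilon_k$, then
\[
\sum_dn^h_d(\theta)Y^d\in1+\mathfrak J,\qquad f\in1+Y_k+\mathfrak J,
\]
and $f$ does not involve $A_k$.
\end{lem}

\begin{proof}
Put $D^\pm=\deg\Pi^\pm$; these numbers do not depend on $d_k$. We reduce the relation $Q_k\mid\Pi^-+\beta_k\Pi^+$ modulo the maximal ideal of $\oo$.

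On $\cC_0(d,\phi)$ we get $z^{d_k}\mid z^{D^-}+\phi_kz^{D^+}$. For generic $\phi$ this gives $d_k\le\min(D^+,D^-)$. The bound is $0$ if $d\in\N\epsilon_k$. This proves the first claim.

For a wall pair we have $D^+=D^-$ by \eqref{tangent}, and $(z-\xi)^{d_k}$ divides $(z-\xi)^{D^+}(1+\phi_k)$. If $d_k\ge2$, the derivative of $\phi_k$ at $\xi$ is nonzero by genericity. Hence $d_k\le D^++1$. If $d\in\N\epsilon_k$, this leaves only $(d,\kappa)=(\epsilon_k,-1)$. In that case $\cC_\xi$ is the residue class of $\xi$, which is one orbit. This proves the second claim. The third is \eqref{tangent}.
\end{proof}

\section{Regular loops}\label{loops}

Fix $\gamma\in\Z^I$, a function $\nu\colon\Z^I\to\Z$, and a family $\vt_h=A^h\Phi_h(Y)$ with $\Phi_h\in\Q[[Y]]$ and $\Phi_h(0)=1$. Let $(R,\mm)$ be an Artinian local $\Q$-algebra. Consider triples $(y,u,A)$ with
\[
y_i\in\mm,\qquad u_i\in1+zR[[z]],\qquad A_i\in R((z))^\times\qquad(i\in I).
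\]
We put $t_i=y_iu_iz^{\gamma_i}$ and $Y_i=t_i\prod_jA_j^{b_{ij}}$. An element $w\in(R[[z]]^\times)^I$ acts by
\begin{equation}\label{gauge}
A_i\mapsto A_i/w_i,\quad y_i\mapsto y_iW_i(0),\quad u_i\mapsto u_iW_i/W_i(0),\qquad W_i=\prod_jw_j^{b_{ij}}.
\end{equation}
This action preserves $Y$. By Weierstrass preparation, each orbit has a unique \emph{normalized} member, with
\[
A_i\in z^{v_i}\bigl(1+z^{-1}\mm[z^{-1}]\bigr).
\]
We call $v\in\Z^I$ its \emph{degree}.

\begin{defn}
A \emph{loop} is an orbit such that, for its normalized member, the nonconstant coefficients of the $u_i$ have algebraically independent residues over $\Q$. The loop is \emph{regular} if $z^{\nu(h)}\vt_h\in R[[z]]$ for all $h\in\Z^I$.
\end{defn}

Let $\Bbbk=\Q(u_{i,r}:i\in I,\ r\geq1)$ be purely transcendental. The datum $u$ of a normalized loop is the same as a ring homomorphism $\Bbbk\to R$. Reducing modulo $\mm$, we see that a regular loop satisfies
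\begin{equation}\label{box}
\nu(h)+\langle h,v\rangle\ge0\quad\text{for all }h.
\end{equation}
In particular only finitely many degrees occur.

\begin{prop}\label{ring}
The regular loops of degree $v$ are pro-represented by a complete local ring $\cR_v$, possibly zero, which is finite over $\Bbbk[[y]]=\Bbbk[[y_1,\dots,y_n]]$. Its rank $m_v$ over $\Bbbk[[y]]$ depends only on the equivalence class of the family $(\vt_h)$.
\end{prop}

\begin{proof}
A substitution acts on triples by $A_i\mapsto A_iU_i(Y)$, and this action commutes with \eqref{gauge}. We have $U_i(Y)\equiv1$ modulo $\mm$. So, after normalization, the action preserves the degree and the residues of $u$, and it multiplies each $y_i$ by a unit. Thus equivalent families define isomorphic functors, and the isomorphism respects the ideal $(y)$.

For representability we may therefore assume that $\vt_{\epsilon_i}=A_i$. For a normalized regular loop, $z^{\nu(\epsilon_i)}A_i$ is then a monic polynomial with nilpotent lower coefficients $q$. Hence $\cR_v$ is the quotient of $\Bbbk[[y,q]]$ by the coefficients of the negative powers of $z$ in all $z^{\nu(h)}\vt_h$. Modulo $(y)$, the condition for $h=-\epsilon_i$ says that this polynomial divides a power of $z$. So the $q$ are nilpotent in $\cR_v/(y)$, and this ring is Artinian. It follows that $\cR_v$ is finite over $\Bbbk[[y]]$, for every family in the class. Finally,
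\[
m_v=\lim_{N\to\infty}\frac{n!}{N^n}\operatorname{length}\bigl(\cR_v/(y)^N\bigr)
\]
depends only on the ring $\cR_v$ and the ideal $(y)$.
\end{proof}

\section{Statements}\label{stat}

From now on we use the equivalence class of Corollary \ref{equiv}. The numbers $m_v\in\N$ then depend only on $B$, $\gamma$ and $\nu$. For a seed with matrix $B$, we define a Laurent polynomial with nonnegative coefficients by
\[
X(\gamma,\nu)=x^\gamma\sum_vm_v\,\hy^{\,v}.
\]

\begin{thm}\label{main}
Let $k$ be admissible, and put
\[
\gamma_k'=-\gamma_k,\qquad\gamma_i'=\gamma_i+[b_{ik}]_+\gamma_k\quad(i\ne k),\qquad\nu'(h')=\nu(h)+[h_k]_+\gamma_k.
\]
Then $X(\gamma,\nu)=(p_k^+)^{\gamma_k}X'(\gamma',\nu')$, where $X'$ is formed in the mutated seed.
\end{thm}

\begin{thm}\label{init}
Assume that the coefficients are principal.
\begin{itemize}
\item[\textup{(1)}] $X(\gamma,\nu)\in\cU$ for all $\gamma$ and $\nu$.
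\item[\textup{(2)}] Let $Z=x^\gamma\sum_{v\in\Delta}c_v\hy^{\,v}$ be a nonzero element of $\cU$, where the $c_v$ are nonzero integers. Put $\nu(h)=-\min_{v\in\Delta}\langle h,v\rangle$. Then $m_v=0$ outside the convex hull of $\Delta$, and $m_{v_0}=1$ for some vertex $v_0$ of this convex hull.
\end{itemize}
\end{thm}

\section{Proof}\label{proof}

\subsection{Idea}

The rank $m_v$ can be computed after inverting $y_k$. Put
\[
\mu=\gamma_k+\sum_jb_{kj}v_j.
\]
This number does not depend on $v_k$. When $y_k$ is inverted, some zeros of $A_k$ may leave $z=0$ and move to the $[-\mu]_+$ nearby zeros of $1+Y_k$. The choice of these zeros produces the factor $(1+\hy_k)^{[-\mu]_+}$. What remains at $z=0$ is a loop with $y_k$ invertible, and such loops are the same for the two seeds.

\subsection{Loops on a wall}

Fix any index $k$ and a point $\theta$ with $\theta^\perp=\Z\epsilon_k$. We use $m=\epsilon_k$ and the family $\vt=\vt^{\theta,+}$. Put $a_\lambda=A^\lambda f^{[-\lambda_k]_+}$ for $\lambda\in\Z^I$. Theorem \ref{wc} gives
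\begin{equation}\label{tri}
\vt_h=a_h+\sum_{d\ne0}n^h_d(\theta)\,t^da_{h+B^*d}.
\end{equation}

A \emph{wall loop} is defined like a loop, with two changes: $y_k$ is a unit of $R$, and its residue is included in the algebraically independent family. By Lemma \ref{shape}, $\vt_h$ can be evaluated on a wall loop, so regularity makes sense.

Let $\mathfrak a=(y_i:i\ne k)$ and fix $N\ge1$. We consider only loops and wall loops with $\mathfrak a^N=0$. By Lemma \ref{shape}, the sum \eqref{tri} is then finite, and each $t^d$ in it lies in $\mathfrak aR((z))$. Inverting \eqref{tri}, we express $a_h$ as a finite $\Z$-linear combination of elements $t^d\vt_\lambda$ with $d\in\N^I$. Take $h=\pm\epsilon_i$. We obtain a number $D$ such that all regular loops and all regular wall loops satisfy
\begin{equation}\label{bound}
z^DA_i^{\pm1}\in R[[z]]\quad(i\ne k),\qquad z^DA_k\in R[[z]],\qquad z^Df/A_k\in R[[z]].
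\end{equation}

For the normalized member, $P_i=z^DA_i$ is therefore a monic polynomial of degree $v_i+D$. Let $q$ be the list of all lower coefficients of the $P_i$. The regular wall loops of degree $v$ are pro-represented by a quotient
\[
\cE_v=\Bbbk(y_k)[[y_i\ (i\ne k),\,q]]/I_v.
\]
We set $\cE_v=0$ if some $v_i+D$ is negative.

\subsection{Factorization identity}\label{factid}

Let $L$ be an algebraic closure of $\Bbbk((y_k))$. For a $\Bbbk[[y_k]]$-algebra $S$, we write $S_L=S\otimes_{\Bbbk[[y_k]]}L$.

\begin{prop}\label{key}
\[
\dim_L(\cR_v/\mathfrak a^N)_L=\sum_{j=0}^{[-\mu]_+}\binom{[-\mu]_+}{j}\operatorname{length}\cE_{v-j\epsilon_k}.
\]
In particular $\cE_v$ is Artinian, and it is zero if $\cR_v=0$.
\end{prop}

\begin{proof}
\emph{Step 1: a presentation of $\cR_v/\mathfrak a^N$.}
Let $S$ be the algebra over $\Bbbk[[y]]/\mathfrak a^N$ which classifies monic divisors $P_i$ of $z^{2D}$ of degree $v_i+D$, for $i\ne k$. If $S=0$, both sides vanish by \eqref{bound}. Otherwise $S$ is finite and local, and its reduced ring is $\Bbbk[[y_k]]$.

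Since $f$ does not involve $A_k$, it defines an element of $S[[z]][z^{-1}]$. Choose $D'\ge2D$ with $z^{D'}f\in S[[z]]$. By Weierstrass preparation, $z^{D'}f$ is a unit times a monic polynomial $F$ of degree $D'$. Let $S'$ be the finite $S$-algebra which classifies monic divisors $P_k$ of $F$ of degree $v_k+D$. It is local or zero, because $F$ reduces to $z^{D'}$.

All the $a_\lambda$, and hence all the $\vt_h$, define elements of $S'[[z]][z^{-1}]$. By \eqref{bound}, $\cR_v/\mathfrak a^N$ is the quotient of $S'$ by the coefficients of the negative powers of $z$ in the $z^{\nu(h)}\vt_h$.

\emph{Step 2: splitting over $L$.}
The ring $S_L$ is Artinian local with residue field $L$. Modulo nilpotents we have $f=1+y_ku_kz^\mu$. Hence the reduction of $F$ is a power of $z$ times a polynomial of degree $[-\mu]_+$. If $\mu<0$, the latter is the Weierstrass polynomial of $z^{-\mu}+y_ku_k$. It is an Eisenstein polynomial, so its roots are nonzero and distinct. They are algebraic over
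\[
L_0=\Q(u_{k,r}:r\geq1)((y_k)).
\]
Hensel's lemma gives
\[
F=F_0\prod_{j=1}^{[-\mu]_+}(z-z_j)\quad\text{in }S_L[z],
\]
where $F_0$ reduces to a power of $z$ and the $z_j$ are units with distinct residues.

Over an Artinian local $S_L$-algebra $R$, a monic divisor of $F$ is uniquely of the form
\[
P_k=P_k^0\,w_J,\qquad P_k^0\mid F_0,\qquad w_J=\prod_{j\in J}(z-z_j),
\]
for a subset $J\subset\{1,\dots,[-\mu]_+\}$. Accordingly, $(\cR_v/\mathfrak a^N)_L$ is a product of algebras $\cR^J$. It remains to show that
\[
\dim_L\cR^J=\operatorname{length}\cE_{v^J},\qquad v^J=v-|J|\epsilon_k.
\]

\emph{Step 3: comparison with wall loops.}
The polynomial $w_J$ is a unit of $R[[z]]$. Applying \eqref{gauge}, we replace $A_k$ by $z^{-D}P_k^0$, and $(y_i,u_i)$ by
\begin{equation}\label{twist}
\Bigl(y_i\,w_J(0)^{b_{ik}},\ u_i\,\bigl(w_J/w_J(0)\bigr)^{b_{ik}}\Bigr).
\end{equation}
This does not change $(y_k,u_k)$. The $u_{i,r}$ with $i\ne k$ are algebraically independent over $L_0$. On residues, \eqref{twist} is a unitriangular affine change of them with coefficients algebraic over $L_0$. So the result is a normalized wall loop of degree $v^J$. The equations of Step 1 say exactly that it is regular.

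Now let $q$ be the lower coefficients of $P_k^0$ and of the $P_i$ with $i\ne k$. Lift the $z_j$ to power series over $L$ in the $y_i$ and the coefficients of the $P_i$, for $i\ne k$. Then \eqref{twist} and $q\mapsto q$ define a local homomorphism
\[
\iota\colon\Bbbk(y_k)[[y_i\ (i\ne k),\,q]]\longrightarrow L[[y_i\ (i\ne k),\,q]].
\]

We claim that $\cR^J$ is the quotient of the target by $\iota(I_{v^J})$. We have seen that a point of $\cR^J$ gives a point of this quotient. Conversely, a point of the quotient gives a regular wall loop. By \eqref{bound}, we have $P_i\mid z^{2D}$ for $i\ne k$. So the point defines a map from $S_L$, under which the chosen lifts agree with the $z_j$. Moreover $z^{D'}f$ is $F_0$ times a unit of $R[[z]]$, so \eqref{bound} gives $P_k^0\mid F_0$. This proves the claim.

The map $\iota$ sends a regular system of parameters to a regular system of parameters. Hence it is faithfully flat and its closed fibre is a field. Base change along such a map preserves lengths.
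\end{proof}

The localization of $\Bbbk[[y]]$ at $\mathfrak a$ is regular of dimension $n-1$. So the left side of Proposition \ref{key}, divided by $\binom{N+n-2}{n-1}$, tends to $m_v$. Writing $\cE_{v,N}$ to show the dependence on $N$, we obtain
\begin{equation}\label{limit}
X(\gamma,\nu)=\lim_{N\to\infty}\binom{N+n-2}{n-1}^{-1}\sum_v\operatorname{length}(\cE_{v,N})\;x^\gamma\hy^{\,v}(1+\hy_k)^{[-\mu]_+}.
\end{equation}
Here $v$ runs over the finite set \eqref{box}, so the limit is taken in a fixed finite-dimensional space.

\subsection{Proof of Theorem \ref{main}}

Since $\theta_k=0$, we have $\theta'=\theta$. For $B'$ we use the family $\vt'^{\,\theta,+}$. Apply Theorem \ref{mut} at $\theta-s\epsilon_k$ and let $s\to+0$. This gives
\begin{equation}\label{across}
\vt_h^{\theta,-}=t_k^{[h_k]_+}\,\vt'^{\,\theta,+}_{h'}.
\end{equation}

Take a wall loop for $B$ of degree $v$. For its normalized member, the residue of $f$ is that of $1+y_ku_kz^\mu$. So $f$ is a unit of $R((z))$ whose residue has order $-[-\mu]_+$. Replace $A_k$ by $A_k/f$, and then apply \eqref{mono}, transforming $y$ and $u$ by the same rule as $t$. The exponents of $z$ in $t'$ are then $\gamma'$.

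This operation is compatible with \eqref{gauge}. It is invertible, because $f$ does not involve $A_k$. On normalized members it inverts $y_k$ and $u_k$. For $i\ne k$, it multiplies $y_i$ by a unit, and it multiplies the residue of $u_i$ by a series depending only on the residues of $y_k$ and $u_k$. Hence it preserves algebraic independence and the ideal $\mathfrak a$. We get a bijection onto the wall loops for $B'$ of degree $v'$, where
\[
v_k'=-v_k+\sum_i[-b_{ki}]_+v_i-[-\mu]_+,\qquad v_i'=v_i\quad(i\ne k).
\]

Replacing $A_k$ by $A_k/f$ turns $\vt_h^{\theta,-}$ into $\vt_h^{\theta,+}$. Also $t_k$ is $z^{\gamma_k}$ times a unit of $R[[z]]$. By \eqref{across} and the definition of $\nu'$, the bijection preserves regularity. Therefore $\cE_{v,N}\simeq\cE'_{v',N}$.

Finally, $\mu'=-\mu$, and \eqref{ymut} gives
\[
x'^{\gamma'}=x^\gamma\bigl(p_k^+(1+\hy_k^{-1})\bigr)^{-\gamma_k},\qquad
\hy'^{\,v'}=\hy^{\,v}\,\hy_k^{[-\mu]_+}(1+\hy_k^{-1})^{\gamma_k-\mu}.
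\]
Hence
\[
(p_k^+)^{\gamma_k}\,x'^{\gamma'}\hy'^{\,v'}(1+\hy_k')^{[-\mu']_+}=x^\gamma\hy^{\,v}(1+\hy_k)^{[-\mu]_+}.
\]
The theorem follows by comparing \eqref{limit} for the two seeds term by term.\qed

\subsection{Proof of Theorem \ref{init}}

(1) The exponent of $x_k$ in $x^\gamma\hy^{\,v}$ is $\mu$. So each term of \eqref{limit} satisfies the divisibility condition at $k$ in \S\ref{seeds}. This linear condition passes to the limit, and \eqref{limit} holds for every $k$.

\smallskip
\noindent(2) The first assertion is \eqref{box}. For the second, choose $\theta$ with $\theta^\perp=0$ and use the family $\vt^\theta$. Let $v_0$ be the point of $\Delta$ which minimizes $\langle\theta,\cdot\rangle$. It is a vertex of the convex hull. Put $g=\gamma+Bv_0$. We claim that
\begin{equation}\label{ineq}
n_d^h(\theta)\ne0\ \Longrightarrow\ \nu(h)+\langle h,v_0\rangle+\langle g,d\rangle\ge0.
\end{equation}

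Take a solution $Q$ of degree $d$ with small roots. Substitute $x_j=Q_j$ and $p_j^+/p_j^-=\tau_jz^{h_j}$ in $Z$, so that $\hy_j=\tau_j\psi_j$. The roots of $Q_j$ are simple, and $1+\hy_j$ vanishes at them. Since $Z\in\cU$, the resulting rational function has no pole in the open unit disc except at $z=0$. Its order there is at least $-\nu(h)$.

On the other hand, its number of zeros minus poles in this disc is the order at $0$ of its leading part for the Gauss valuation. This leading part comes from the term $v_0$ alone, and it has order $\langle h,v_0\rangle+\langle g,d\rangle$. This proves \eqref{ineq}.

By \eqref{ineq}, the loop with $A_i=z^{(v_0)_i}$ is regular for all $(y,u)$. Let $A_i=z^{(v_0)_i}(1+e_i)$ be any normalized regular loop of degree $v_0$, and suppose that all $e_i$ vanish modulo $\mm^r$ for some $r\geq1$. Take $h$ with $\nu(h)+\langle h,v_0\rangle=0$. Modulo $\mm^{r+1}$, the series $\Phi_h(Y)$ has the same value as for $e=0$, because $y_i\in\mm$. That value is a unit of $R[[z]]$. Hence $\sum_ih_ie_i$ is regular modulo $\mm^{r+1}$. It involves only negative powers of $z$, so it vanishes modulo $\mm^{r+1}$.

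These $h$ span $\Q^I$, since $v_0$ is a vertex. By induction on $r$ we get $e=0$. Thus $\cR_{v_0}=\Bbbk[[y]]$ and $m_{v_0}=1$.\qed

\section{Applications for cluster algebras}\label{appl}

\subsection{Laurent positivity}

\begin{proof}[Proof of Theorem \ref{B}]
Start at the seed which contains the cluster monomial, and write the monomial as $x^g$ with $g\in\N^I$. With principal coefficients it lies in $\cU$. Theorem \ref{init} (2), with $\Delta=\{0\}$, shows that the multiplicities for $(\gamma,\nu)=(g,0)$ are $m_0=1$ and $m_v=0$ for $v\ne0$. The multiplicities do not depend on the coefficients, so $x^g=X(g,0)$ for any coefficients.

Now apply Theorem \ref{main} at each step of the admissible sequence. In the last seed the monomial equals $p\cdot X(\gamma,\nu)$ with $p\in\PP$, where $(\gamma,\nu)$ is obtained from $(g,0)$ by the rules of that theorem.
\end{proof}

\begin{cor}[{\cite[conjecture following Theorem 3.1]{FZ}}]
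In every cluster algebra in the sense of \cite{FZ}, the expansion of any cluster variable in any cluster has coefficients in $\N\PP$.
\end{cor}

\subsection{Upper cluster algebras}

\begin{proof}[Proof of Theorem \ref{C}]
By Theorems \ref{init} (1) and \ref{main}, each $X(\gamma,\nu)$ lies in $\cU$ and has a nonnegative Laurent expansion in every seed reached by an admissible sequence. We show that these elements span $\cU$.

The ring $\cU$ is graded by $\deg x_i=\epsilon_i$ and $\deg\hy_j=0$. So it suffices to consider a homogeneous element $Z$, as in Theorem \ref{init} (2). The element $Z-c_{v_0}X(\gamma,\nu)$ is again a homogeneous element of $\cU$. Its support lies in the convex hull of $\Delta$ and omits the vertex $v_0$. We conclude by induction on the number of lattice points in the convex hull of the support.
\end{proof}

\end{document}
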